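\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\Aa}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\W}{\mathbb W}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cD}{\mathcal D}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}
\newcommand{\Ainf}{A_{\mathrm{inf}}}\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\crys}{{\mathrm{crys}}}\newcommand{\an}{{\mathrm{an}}}
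\newcommand{\hot}{\mathbin{\widehat\otimes}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\ev}{ev}

\title{A local Fontaine--Mazur theorem for Raynaud generic fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. We show that every crystalline representation of $G_K$ is, up to a Tate twist, a quotient of the \'etale cohomology of the Raynaud generic fiber of a smooth quasi-projective $\cO_K$-scheme. Likewise, every de Rham representation comes from a smooth quasi-compact rigid space. There is no restriction on the Frobenius eigenvalues or on the Hodge filtration. The quotient maps exist at the level of complexes of sheaves, and conversely we prove that all quotients of this kind are crystalline, respectively de Rham, without any properness assumption. This gives a geometric characterization of both classes of representations.
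\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Crystalline representations and Raynaud generic fibers}
Let $K$ be a finite extension of $\Q_p$, let $G_K$ be its absolute Galois group and put $C=\widehat{\overline K}$. A scheme $X$ of finite type over $\cO_K$ has an algebraic generic fiber $X_K$ and a Raynaud generic fiber $\widehat X_K$. Kubrak and Prikhodko proved in \cite{KP} that for a smooth Hodge-proper scheme or stack the two fibers have the same geometric $\Q_p$-cohomology, and that this cohomology is crystalline. They obtained the same conclusion in a range of degrees when only the first few de Rham cohomology groups are finitely generated.

In this paper we drop all such finiteness conditions and determine which Galois representations are then produced by $\widehat X_C$. The groups $H^i(\widehat X_C,\Q_p)$ are now usually infinite-dimensional, so we first have to say what it means for a representation to appear in them. For a rigid space $X$ over $K$ let $R(X)$ be the complex of sheaves $S\mapsto R\Gamma_{\text{\'et}}(X\times S,\Z_p)$ on smooth rigid $K$-spaces, considered up to isogeny (see Section \ref{ss:not}).

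\begin{defn}\label{def:occur}
A finite-dimensional $\Q_p$-representation $V$ of $G_K$ \emph{occurs} in a quasi-compact separated rigid space $X$ if, for some $i$, there is a morphism $R(X)\to V[-i]$ which induces a surjection $H^i(X_C,\Q_p)\twoheadrightarrow V$.
\end{defn}

\begin{ex}
\begin{enumerate}
\item If $X$ is smooth and projective, then $R(X)$ splits by hard Lefschetz. So the representations that occur in $X$ are exactly the quotients of the groups $H^i(X_C,\Q_p)$.
\item Subrepresentations would not give a useful notion. By Lemmas \ref{lem:torus} and \ref{lem:gamma}, the group $H^1(\widehat{\mathbb G}_{m,C},\Q_p(1))$ contains $C$. It therefore contains every irreducible representation with finite image, ramified or not.
\end{enumerate}
\end{ex}

Our main result is the following.

\begin{thm}\label{thm:A}
A representation $V$ of $G_K$ is crystalline if and only if some Tate twist of $V$ occurs in $\widehat X_K$ for a smooth quasi-projective $\cO_K$-scheme $X$. In particular, every crystalline representation is a quotient of $H^i(\widehat X_C,\Q_p(j))$ for some such $X$ and some $i,j$.
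\end{thm}

\begin{rem}
Fontaine and Mazur \cite{FMa} conjectured that over a number field the conditions coming from $p$-adic Hodge theory, together with finite ramification, characterize the irreducible representations of geometric origin. Over $K$ the analogous statement for algebraic varieties is false. Indeed, Frobenius eigenvalues of geometric origin are algebraic numbers, which excludes even most unramified characters. By \cite{KP}, Raynaud generic fibers of Hodge-proper stacks satisfy the same restriction. Theorem \ref{thm:A} says that without Hodge-properness crystallinity is the only restriction that remains. Note that $X$ is still an algebraic scheme.
\end{rem}

\subsection{Generalization: de Rham representations}
If one allows bad reduction, the same construction gives all de Rham representations.

\begin{thm}\label{thm:B}
A representation $V$ of $G_K$ is de Rham if and only if some Tate twist of $V$ occurs in a smooth quasi-compact separated rigid space over $K$.
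\end{thm}

The ``only if'' parts of the two theorems are proved in Theorem \ref{thm:real}, and the ``if'' parts in Theorem \ref{thm:conv}.

\begin{rem}
The closest earlier realization result that we know is the theorem of Breuil and Kisin \cite{Ki} that crystalline representations with Hodge--Tate weights in $\{0,1\}$ come from $p$-divisible groups. In the other direction, comparison theorems for non-proper spaces were established by Colmez--Nizio\l\ \cite{CN} and Bosco \cite{Bo1,Bo2}. Our proof of the ``if'' parts rests on the comparisons of \cite{BMS} and \cite{Bo1}.
\end{rem}

Definition \ref{def:occur} asks for more than a surjection of Galois modules, and the proof of the ``if'' parts uses this. We do not know the answer to the following question.

\begin{question}
Let $X$ be a smooth $\cO_K$-scheme of finite type. Is every finite-dimensional quotient of the $G_K$-module $H^i(\widehat X_C,\Q_p)$ crystalline?
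\end{question}

\subsection{Plan of the proof}
The $p$-adic \'etale cohomology of a $p$-adic torus decomposes according to the Frobenius orbits of monomials. With coefficients in a truncated logarithm sheaf, as in the theory of the polylogarithm, the orbit of the coordinate $T$ contributes a summand $\cH$ that is close to the period ring $\Ainf[\frac1p]/\mu^r$ (Proposition \ref{prop:key}). Endomorphisms of the torus act on $\cH$. The map $T\mapsto T^p$ gives a section of Frobenius. One translation $T\mapsto aT$ is enough to recover the factor $B_\dR^+/t^r$, its $K$-linear structure and its filtration (Lemma \ref{lem:transl}). Consequently the syntomic description of $V$ in the style of Fontaine--Messing \cite{FMe} can be written as a matrix of geometric operators (Section \ref{ss:pres}). For weights $0$ and $1$ this is close to Honda's construction of formal groups \cite{Ho}.

The matrix has coefficients in $\Q_p$, whereas geometry only provides coefficients in $\Q$. To deal with this we multiply by a surface whose cohomology contains a Banach space with trivial Galois action and infinitely many commuting shift operators. Every sequence of $p$-adic integers is the system of eigenvalues of these shifts on some one-dimensional quotient (Section \ref{ss:coef}). This is where the transcendental Frobenius eigenvalues come from.

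It remains to see that the fiber of a rational matrix of geometric operators is a summand in the cohomology of a smooth scheme. We do this first, in Section \ref{s:geom}. Since the cohomology is not invariant under the closed disc, the gluing is done with projective lines. Finally, in Section \ref{s:conv} we prove the converse by evaluating a morphism $R(X)\to V[-i]$ on the torus.

\subsection{Notations and conventions}\label{ss:not}
\begin{enumerate}
\item The residue field $k$ of $K$ has $q$ elements, $K_0=W(k)[\frac1p]$, and $\chi$ is the cyclotomic character. We fix $\eps=(1,\zeta_p,\dots)\in C^\flat$, which gives a generator $\gamma$ of $\Gamma=\Z_p(1)$. As usual $\mu=[\eps]-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $t=\log[\eps]$.

\item Let $\cD$ be the idempotent completion of the isogeny category of $\lim_m D(\mathrm{Sm}_K,\Z/p^m)$, where $\mathrm{Sm}_K$ is the big \'etale site of smooth rigid $K$-spaces. Then $R(X)\in\cD$, and we write $R(X,Z)=\fib(R(X)\to R(Z))$. For an $\cO_K$-scheme we put $R(X)=R(\widehat X_K)$. An object $M\in\cD$ has a stalk $M(C)$, obtained by taking the geometric stalks at $\Spa K$ modulo $p^m$, passing to the limit and inverting $p$. For $X$ quasi-compact and separated, $R(X)(C)=R\Gamma(X_C,\Q_p)$.

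We say that $X$ \emph{realizes} $M$ if some $M(j)[i]$ is a retract of $R(X)$. We will often use that if an arrow is a retract of another arrow, then the same holds for their fibers.

\item We use the following standard properties of \'etale cohomology \cite{Hu}. There is a Mayer--Vietoris triangle for closed covers. The object $R(X,Z)$ does not change under blow-ups with center in $Z$. The K\"unneth formula holds for products with a proper algebraic variety, so all constant sections of $Z\times\PP^1$ induce the same map to $R(Z)$. For smooth $Z$ one has $R(Z\times\Aa^{1,\an})=R(Z)$, by purity.

\item On the $v$-site of $\Spa K$ \cite{Sc} we put $\W=W(\cO^{\flat\circ\circ})$ and $\cQ=W(\cO^\flat)/\W$. Modulo $p^m$ both are acyclic on affinoid perfectoids. Since $\varphi-1$ is bijective on $\W$, we have
\begin{equation}\label{eq:AS}
\Z_p\simeq\fib(1-\varphi^{-1}\colon\cQ\to\cQ).
\end{equation}
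We regard $v$-sheaves on $\Spa K$ as $G_K$-equivariant sheaves on $\Spa C$. They define objects of $\cD$ by taking $v$-cohomology modulo $p^m$. Infinite direct sums of sheaves are $p$-completed.
\end{enumerate}

\section{Realizing fibers of geometric operators}\label{s:geom}
We work over a base $\cO$ which is either $\cO_K$ (the \emph{integral case}) or $K$ (the \emph{analytic case}). An object of $\cD$ is called \emph{realizable} if it is realized by a smooth quasi-projective $\cO_K$-scheme in the integral case, and by a smooth quasi-compact separated rigid space in the analytic case.

\subsection{From pairs to smooth schemes}
\begin{defn}
A \emph{coordinate pair} is an $\cO$-scheme $W$ of finite type with a closed subscheme $W_0$, such that the irreducible components of $W$ and $W_0$ are smooth over $\cO$, and $(W,W_0)$ is \'etale locally isomorphic to a pair of unions of coordinate subspaces of an affine space. If $W_0=\varnothing$ we call $W$ a \emph{coordinate scheme}.
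\end{defn}

\begin{lem}\label{lem:pair}
Let $(W,W_0)$ be a quasi-projective coordinate pair. In the integral case $R(W,W_0)$ is realizable. In the analytic case $R(\Omega,\Omega\cap W_0^\an)$ is realizable for every quasi-compact open $\Omega\subset W^\an$.
\end{lem}
\begin{proof}
Consider the integral case. Embed $W$ as a closed subscheme of a smooth quasi-projective scheme $A_0$, and put
\[
W'=W\times\{0,\infty\}\cup W_0\times\PP^1\subset A_0\times\PP^1.
\]
The involution $z\mapsto z^{-1}$ acts trivially on $R(A_0\times\PP^1)$ and on $R(W_0\times\PP^1)$. By Mayer--Vietoris, the anti-invariant part of $R(A_0\times\PP^1,W')$ is $R(W,W_0)[-1]$.

Lift local coordinates from $W$ to $A_0$ and complete them by functions vanishing on $W$. This shows that the components of $W'$ are, \'etale locally on $A_0\times\PP^1$, simultaneously coordinate subspaces. This property is preserved when one of them is blown up. Blowing up their strict transforms one after another, we obtain a smooth quasi-projective $A$ with a relative simple normal crossings divisor $D$ such that $R(A,D)=R(A_0\times\PP^1,W')$.

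We now remove the components of $D$ one at a time. Write $D=D_1\cup D'$, let $s$ be the canonical section of $\cO(D_1)$, and set
\[
X=\{(u,v)\in\cO(D_1)\oplus\cO_A\mid uv=s\}\xrightarrow{\ \pi\ }A.
\]
Then $X$ is smooth and $\pi^{-1}D'$ is a relative simple normal crossings divisor. By induction it suffices to show that $R(A,D)(-1)[-1]$ is a retract of $R(X,\pi^{-1}D')$.

The function $v$ is invertible outside $\pi^{-1}D$. Cup product with its Kummer class $(v)$ gives a map
\[
R(A,D)(-1)[-1]\to R(X,\pi^{-1}D)\to R(X,\pi^{-1}D').
\]
For the opposite direction, the Mayer--Vietoris boundary of the standard open cover of $\PP^1$, followed by the trace, defines a map
\[
\mathrm{res}\colon\cofib\bigl(R(Z\times\Aa^1)\to R(Z\times\Gm)\bigr)\to R(Z)(-1)[-1].
\]
It is natural in $Z$, and it sends $z\cup(v)$ to $z$ after fixing the sign. The scheme $X$ contains $A\times\Gm=\{v\neq0\}$ and $D_1\times\Aa^1=\{u=0\}$. Restriction to these maps $R(X,\pi^{-1}D')$ to the fiber of
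\[
R(A\times\Gm)\to\cofib\bigl(R(D_1\times\Aa^1)\to R(D_1\times\Gm)\bigr),
\]
where all terms are taken relative to the preimage of $D'$. Then $\mathrm{res}$ maps this fiber to $R(A,D)(-1)[-1]$. The composite of the two maps is the identity.

In the analytic case choose a quasi-compact open of $A_0^\an$ that meets $W^\an$ in $\Omega$, and restrict everything to its preimages. In the last step $\Aa^1$ and $\Gm$ are replaced by the closed unit disc and the unit circle. The space $X$ is replaced by any quasi-compact open that lies over the chosen open of $A^\an$ and contains the two subspaces to which we restricted.
\end{proof}

\subsection{Matrices of endomorphisms}
\begin{prop}\label{prop:cone}
Let $Y$ be an $\cO$-scheme of finite type with an ample line bundle $\mathcal L$ and a smooth morphism to a coordinate scheme $B$. Assume that each irreducible component of $Y$ is projective over an affine scheme. Let $g_1,\dots,g_l$ be finite endomorphisms of $Y$ that cover \'etale endomorphisms of $B$ and satisfy $g_i^*\mathcal L\simeq\mathcal L$. Let $\Phi$ be a $d\times d$ matrix whose entries are $\Q$-linear combinations of the $g_i^*$.
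\begin{enumerate}
\item In the integral case, $\fib(\Phi\colon R(Y)^d\to R(Y)^d)$ is realizable.
\item In the analytic case, $\fib(\Phi\colon R(Y_1)^d\to R(Y_0)^d)$ is realizable for all quasi-compact opens $Y_0,Y_1\subset Y^\an$ such that $g_i(Y_0)\subset Y_1$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y^\sharp$ be the disjoint union of $d$ copies of $Y$. Clear denominators, multiply by $2$ and add cancelling pairs of terms. We may then assume that the $j$-th row of $\Phi$ is $\sum_{i=1}^s\pm g_{ji}^*$, where $s\geq3$ and each $g_{ji}\colon Y\to Y^\sharp$ is one of the given endomorphisms followed by the inclusion of a copy.

Since $g_{ji}$ is finite, it lifts to a closed embedding $f_{ji}\colon Y\to E$ into a vector bundle $E$ over $Y^\sharp$. We use the same $E$ for all $(j,i)$. We also add to $E$ one trivial coordinate for each pair $(j,i)$, equal to $1$ on $f_{ji}$ and to $0$ on the other embeddings. The images are then pairwise disjoint and miss the zero section $o$. Let $\overline E$ be the projective completion of $E$. The lines joining $f_{ji}(y)$ to the zero section define a map $Y\times\PP^1\to\overline E$, so $f_{ji}^*=g_{ji}^*o^*$. Hence $\Phi$ is a retract of
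\[
\Phi'=\Bigl(\sum_i\pm f_{ji}^*\Bigr)_j\colon R(\overline E)\to R(Y)^d.
\]

Take a smooth projective toric surface with $s$ fixed points and blow them all up. The boundary of the resulting surface $\Sigma$ is a polygon in which the exceptional curves $\Sigma_1,\dots,\Sigma_s$ alternate with $s$ other curves. Identify each $\Sigma_i$ with $\PP^1$ so that its corners are $0$ and $\infty$. Form $W$ by gluing $d$ copies of $Y\times\Sigma$ to $\overline E\times\PP^1$, where $Y\times\Sigma_i$ in the $j$-th copy is attached by $f_{ji}\times\mathrm{id}$. Let $W_0$ be the union of $\overline E\times\{0,\infty\}$ and the products of $Y$ with the non-exceptional boundary curves.

\'Etale locally $f_{ji}$ is a closed embedding of smooth $B$-schemes, so it has the form $Y\times0\subset Y\times\Aa^c$. It follows that $(W,W_0)$ is a coordinate pair. To see that $W$ is quasi-projective, choose an ample bundle $\mathcal N$ on $\Sigma$ of degree $1$ on every $\Sigma_i$. As $\cO_{\overline E}(1)$ is trivial on $E$, the bundles $(\cO_{\overline E}(1)\otimes\mathcal L^m)\boxtimes\cO(1)$ and $\mathcal L^m\boxtimes\mathcal N$ glue. For $m\gg0$ the result is ample on each component of $W$. Each component is projective over an affine scheme, so by d\'evissage Serre vanishing holds for all coherent sheaves on $W$. Hence the glued bundle is ample \cite[Tag 0B5P]{St}.

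The object $R(W,W_0)$ is the fiber of the boundary map
\[
R(\overline E)\otimes R\Gamma_c(\Gm)\to R(Y)^d\otimes R\Gamma_c(\Gm^2)[1],
\]
where $R\Gamma_c(\Gm)=\Z_p[-1]\oplus\Z_p(-1)[-2]$ is the algebraic compactly supported cohomology. This map commutes with the squaring maps of $\PP^1$ and $\Sigma$, so it decomposes according to their eigenvalues $1,2,4$. The part of eigenvalue $1$ is given by the cellular coboundary of the polygon. It is therefore $(\sum_i\pm f_{ji}^*)_j[-1]$, with signs determined by the orientations of the identifications $\Sigma_i\simeq\PP^1$. We choose these, separately in each copy, so as to get $\Phi'[-1]$. Part (1) now follows from Lemma \ref{lem:pair}.

For (2), consider the open subset of $\overline E^\an|_{Y_1}$ obtained by removing the closed sets $f_{ji}(Y^\an\setminus Y_0)$. It contains $o(Y_1)$ and the lines through the $f_{ji}(Y_0)$, which form a quasi-compact set. Choose a quasi-compact open $E_1$ between the two, so that $f_{ji}^{-1}(E_1)=Y_0$. Then $E_1\times\PP^1$ and the copies of $Y_0\times\Sigma$ form a quasi-compact open $\Omega\subset W^\an$, and the same computation applies to $\Omega$.
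\end{proof}

\section{\'Etale cohomology of tori and period sheaves}
\subsection{Decomposition by monomials}
Let $Z$ be a closed polyannulus over $K$ with coordinates $T_1,\dots,T_s$. Let $\widetilde Z\to Z_C$ be the $\Gamma^s$-torsor obtained by extracting $p$-power roots of the coordinates. Then $R(Z)=R\Gamma(\Gamma^s,\widetilde R)$, where $\widetilde R$ is the direct image of $\Z_p$ along $\widetilde Z\to\Spa C$. For $b\in\Z[\frac1p]^s$ we write $T^b$ for the Teichm\"uller lift of the corresponding monomial on the tilt. The following is a form of the usual toric computation (cf.\ \cite{BMS}).

\begin{lem}\label{lem:torus}
The complex $\widetilde R$ is a direct sum indexed by the orbits of multiplication by $p$ on $\Z[\frac1p]^s$. If $b\ne0$ and the monomial with exponent $b$ has supremum norm $1$, then the summand of the orbit of $b$ is $\cQ\,T^b[-1]$. Different representatives of an orbit are related by $x\,T^{pb}=\varphi^{-1}(x)\,T^b$.
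\end{lem}
\begin{proof}
Let $S$ be affinoid perfectoid over $C$. Then $S\times_C\widetilde Z$ is affinoid perfectoid, and the monomials form an orthogonal basis of its tilted ring $A^\flat$ over $\cO^\flat(S)$. By \eqref{eq:AS} its cohomology with coefficients in $\Z/p^m$ is the fiber of $\varphi-1$ on $W_m(A^\flat)/W_m(A^{\flat\circ\circ})$. This quotient is the algebraic direct sum of its monomial components. On the components of a non-zero orbit $\varphi$ is a bijective shift. So $\varphi-1$ is injective there, and its cokernel is identified with any one component.
\end{proof}

We will apply this to monomial maps $g$, whose coordinates are constants times monomials. A choice of $p$-power roots of the constants lifts $g$ to the covers. For each element $h'$ of the Galois group of the source there is then a unique $h$ in that of the target with $g^*h=h'g^*$. The pullback on $R(Z)$ is induced by the homomorphism $h'\mapsto h$ and by the action of $g^*$ on monomials. This description is strictly compatible with composition of the lifts.

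\begin{lem}\label{lem:gamma}
Let $\Lambda$ be a $p$-complete torsion-free $\Z_p$-module with an action of $\Gamma\rtimes G_K$ that is discrete modulo every $p^m$. Put $\eta=\gamma\otimes[\eps]$. Then $R\Gamma(\Gamma,\Lambda\hot\cQ T)$ is concentrated in degree $0$, and
\[
(\Lambda\hot\cQ T)^\Gamma\xrightarrow{\ \sim\ }\bigl((\Lambda\hot\W)/(\eta-1)\bigr)(-1),\qquad x\mapsto(\eta-1)\tilde x,
\]
where $\tilde x$ is a lift of $x$ to $\Lambda\hot W(\cO^\flat)$.
\end{lem}
\begin{proof}
Modulo $p^m$ the operator $\gamma-1$ is locally nilpotent on $\Lambda$, while $\mu$ is invertible in $W(\cO^\flat)$. So $\eta-1$ is bijective on $\Lambda\hot W(\cO^\flat)$, and we apply the snake lemma. The twist arises because $\sigma\eta\sigma^{-1}=\eta^{\chi(\sigma)}$ for $\sigma\in G_K$.
\end{proof}

\subsection{The key construction}
Fix $n\geq1$ and put $r=n+1$. Let $\zeta\in K_0$ be a primitive $(q-1)$-st root of unity. Fix a non-zero $a\in\cO_K$ which is algebraic over $\Q$, is not a root of unity, and generates $K$ over $\Q_p$. We take $a\in1+\mathfrak m_K$ in the integral case and $a\in\mathfrak m_K$ in the analytic case. Such elements exist by Krasner's lemma. Choose a system of $p$-power roots $a^\flat$ and define the Kummer cocycle $\kappa$ by $\sigma(a^\flat)=\eps^{\kappa(\sigma)}a^\flat$.

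\begin{construction}\label{con:Y}
Let $\T$ be the split torus over $\cO$ with coordinates $T,x_1,y_1,\dots,x_n,y_n$. Let $\tau_i$ be the automorphism that multiplies $x_i$ by $T^{q-1}$ and $y_i$ by $a^{q-1}$. The $\tau_i$ commute with each other and with the endomorphisms
\[
F(T,x_i,y_i)=(T^p,x_i^p,y_i),\quad [a](T,x_i,y_i)=(aT,x_iy_i,y_i),\quad [\zeta](T,x_i,y_i)=(\zeta T,x_i,y_i).
\]
Let $I_\infty$ be an infinite chain of projective lines, in which the point $1$ of each line is glued to the point $0$ of the next. Let $\Z$ act by shifting three steps, with quotient a triangle $I_3$. Put $Y_T=(\T\times I_\infty^n)/\Z^n$, where $\Z^n$ acts on $\T$ through the $\tau_i$. This scheme is smooth and affine over $I_3^n$, and $F,[a],[\zeta]$ act on it.

Let $Y_U$ be obtained from two copies of $\Gm\times\PP^1$ by gluing the curves $(U,0)$ and $(U,1)$ of the second copy to the disjoint curves $(U,0)$ and $(U^p,U)$ of the first. For a prime $\ell\equiv1\bmod p$ define $S_\ell$ by $(U,z)\mapsto(U^\ell,U^{(\ell-1)/p}z)$ on the first copy and by $(U,z)\mapsto(U^\ell,z)$ on the second. These maps agree on the gluing curves, and each of these curves is its own preimage. So $S_\ell$ is a finite \'etale endomorphism of $Y_U$.

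Put $Y=Y_T\times Y_U$ and $B=I_3^n\times Y_U$. The divisor $z=\infty$ on $Y_U$ is $S_\ell$-invariant, and it is ample by the criterion used in Proposition \ref{prop:cone}. Together with an ample bundle on $I_3^n$ it gives an invariant ample bundle on $Y$. Thus Proposition \ref{prop:cone} applies to any finite set of words in $F,[a],[\zeta],S_\ell$.

In the analytic case, $R(Y)$ will denote the pro-object formed by the $R(Y_0)$, where $Y_0$ runs over the quasi-compact opens of $\{|T|\leq1,\ |U|=1\}\subset Y^\an$. This region is stable under all our endomorphisms.
\end{construction}

\begin{construction}\label{con:H}
Consider the ring and the sheaf
\[
\cR=\Ainf[\tfrac1p][e]/(\mu,e)^r,\qquad\cH=\W\otimes_{\Ainf}\cR=\bigoplus_{j<r}e^j\,(\W/\mu^{r-j}\W)[\tfrac1p].
\]
We let $\sigma\in G_K$ act on both by $f(e)\mapsto\exp(\kappa(\sigma)e)\cdot(\sigma f)(\chi(\sigma)e)$, and we let $\varphi$ act on the coefficients only. The series $t=\log(1+\mu)$ and $t/\mu$ define elements of $\cR$, and the second is a unit.

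Since $\xi\equiv p\bmod\varphi^{-1}(\mu)$, we have $\cR=\cR'\times\cR''$ with
\[
\cR'=B_\dR^+[e]/(t,e)^r,\qquad\cR''=\Ainf[\tfrac1p][e]/(\varphi^{-1}(\mu),e)^r.
\]
Accordingly $\cH=\cH'\oplus\cH''$, and we write $x=x'+x''$. Frobenius kills $\cH'$ and maps $\cH''$ isomorphically onto $\cH$. Let $s\colon\cH\to\cH''\subset\cH$ be the inverse of this isomorphism.

Finally, let $\cA$ be the $p$-completed free $\Z_p$-module on symbols $U^m$, for integers $m>0$ prime to $p$, with trivial Galois action.
\end{construction}

\begin{prop}\label{prop:key}
The object $(\cH\hot\cA)(-2n-1)[-2n-2]$ is a retract of $R(Y)$. The inclusion and the retraction commute with the endomorphisms above, which act on $\cH\hot\cA$ by
\[
F^*=p^{n+1}s,\qquad[\zeta]^*=\zeta,\qquad[a]^*f(e)=[a^\flat]f(e+t),\qquad S_\ell^*U^m=U^{\ell m}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: removing the projective lines.} By Mayer--Vietoris, $R(Y)$ is the limit of $R(-)$ over the finite gluing diagram of $Y$. Each term of the diagram is a product of $\T\times\Gm$ and some projective lines. Replace these lines by $\Aa^{1,\an}=\PP^{1,\an}\setminus\infty$, or by points. We get two more diagrams, the first mapping to the original one and the original one mapping to the second. Both maps are equivariant, and their composite is an equivalence on $R(-)$. Hence $R(Y)$ has as an equivariant retract the complex of homotopy fixed points of $\tau_1,\dots,\tau_n$ and $F_U\colon U\mapsto U^p$ on $R(\T\times\Gm)$. In the analytic case the last object is the pro-object given by the polyannuli with outer radius $|T|=1$ and with $|U|=1$.

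\emph{Step 2: choosing the monomials.} Consider the monomials $T^{p^j}U^b$ with $j\in\Z$ and $b\in\Z[\frac1p]_{>0}$. Both this set and its complement are preserved by all our maps. By Lemma \ref{lem:torus} they contribute a direct summand
\[
R\Gamma\Bigl(\Gamma^{2n+2},\ \bigoplus_{b>0}\cQ\,TU^b\Bigr)[-1].
\]
These monomials have norm $1$ on all the polyannuli. So in the analytic case the summand is a constant pro-object, and from now on the two cases are the same.

\emph{Step 3: the variable $U$.} Work modulo a power of $p$. The factor of $\Gamma^{2n+2}$ belonging to $U$ acts on $\cQ\,TU^b$ by $[\eps^b]$. Its cohomology is the kernel $\cQ_b$ of $[\eps^b]-1$ on $\cQ$, placed in degree $0$. The map $F_U^*$ is the inclusion $\cQ_b\subset\cQ_{pb}$, and $\bigcup_j\cQ_{p^jb}=\cQ$. So $F_U^*-1$ is injective on $\bigoplus_b\cQ_b$, with cokernel $\bigoplus_{p\nmid m}\cQ\,U^m$. After taking fixed points of the $\tau_i$ as well, our summand becomes
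\begin{equation}\label{eq:sum}
R\Gamma(\Delta^n\rtimes\Gamma,\ \cQ T)\hot\cA\,[-2].
\end{equation}
Here $\Gamma$ belongs to $T$. The $i$-th copy of $\Delta=\Z\times\Z_p(1)^2$ is generated by $\tau=\tau_i^*$ and by the elements $\gamma_x,\gamma_y$ belonging to $x_i,y_i$, and it acts trivially on $\cQ T$. The operator $S_\ell^*$ acts on $\cA$ as stated. The other operators act only on the first factor.

\emph{Step 4: the logarithm sheaf.} The $\Q_p$-vector space $M$ spanned by $\Delta$ has the basis $\tau$, $e_T=(q-1)\gamma_x$, $e=(q-1)\gamma_y$. Let $\kappa_T$ be the Kummer cocycle of $T$ on $\Gamma\rtimes G_K$. Evaluating on the roots of $x_i$ and $y_i$, one finds that conjugation by $g\in\Gamma\rtimes G_K$ multiplies $e_T$ and $e$ by $\chi(g)$ and sends $\tau$ to $\tau+\kappa_T(g)e_T+\kappa(g)e$. In the same way, the assignment $h\mapsto h'$ described after Lemma \ref{lem:torus} is given on $M$ by
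\begin{equation}\label{eq:subst}
e_T\mapsto e_T/p\ \text{ for }F,\qquad e\mapsto e-e_T\ \text{ for }[a],\qquad\mathrm{id}\ \text{ for }[\zeta],
\end{equation}
the remaining basis vectors being fixed.

The rational cohomology of $\Delta^n$ is $\wedge^\bullet(M^\vee\otimes\Q^n)$. In degree $2n$ it contains
\[
\Sym^n(\wedge^2M^\vee)=\Sym^nM\otimes(\det M)^{-n}.
\]
The projector onto this summand is given by an element of the monoid algebra $\Q[\mathrm{Mat}_n(\Z)]$: one separates the multidegrees by diagonal matrices and then symmetrizes. The monoid acts on $\Delta^n$ and commutes with all other structure, so it acts on \eqref{eq:sum}. It preserves the finite Hochschild--Serre filtration. Hence a polynomial in the above element is an idempotent on \eqref{eq:sum}, with image
\[
R\Gamma(\Gamma,\Sym^nM\otimes\cQ T)\hot\cA\,(-2n)[-2n-2].
\]
The factor $(\det M)^{-n}$ accounts for the Tate twist, and it multiplies $F^*$ by $p^n$.

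Identify $\Sym^nM$ with $L=\Q_p[e_T,e]/(e_T,e)^r$ by sending $e_T^ie^j\tau^{n-i-j}/(n-i-j)!$ to $e_T^ie^j$. Then $g$ acts by scaling the variables by $\chi(g)$ and multiplying by $\exp(\kappa_T(g)e_T+\kappa(g)e)$. So in Lemma \ref{lem:gamma}, applied to a lattice in $L$, the operator $\eta$ is multiplication by $\exp(e_T)[\eps]$. The relation $\eta=1$ means that $\mu=\exp(-e_T)-1$. Hence $(L\otimes\W)/(\eta-1)=\cH$, with $e_T=-t$, and the Galois action is that of Construction \ref{con:H}. The formulas for $[\zeta]^*$ and $[a]^*$ follow from \eqref{eq:subst}.

It remains to compute $F^*$. Extend $\varphi$ to $L\otimes W(\cO^\flat)$ by $\varphi(e_T)=pe_T$ and $\varphi(e)=e$, so that $\varphi(\eta)=\eta^p$. By Lemma \ref{lem:torus} and \eqref{eq:subst}, $p^{-n}F^*$ acts on $(L\otimes\cQ T)^\Gamma$ by $\varphi^{-1}$. On $\cH$ it therefore acts by
\[
y\mapsto(1+\eta^{1/p}+\dots+\eta^{(p-1)/p})\,\varphi^{-1}(y).
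\]
The element $\eta^{1/p}$ maps to $\zeta_p$ in $\cR'$ and to $1$ in $\cR''$. So this map is $ps$.
\end{proof}

\subsection{The translation operator}
Let $\alpha$ be the $\Ainf$-linear endomorphism $f(e)\mapsto[a^\flat]f(e+t)$ of $\cR$. It induces $[a]^*$ on $\cH$. Put $\partial=\partial/\partial e$ and $\lambda=\log([a^\flat]/a)\in tB_\dR^+$, and consider the operator $\nu=\lambda+t\partial$ on $\cR'$. Let $P$ be the $r$-th power of the minimal polynomial of $a$ over $\Q$.

\begin{lem}\label{lem:transl}
\begin{enumerate}
\item On $\cR'$, the operator $\nu$ and the multiplications by elements of $K$ are polynomials in $\alpha$ with coefficients in $\Q_p$. Moreover $\nu^h\cR'=t^h\cR'$ for all $h$.
\item The operator $P(\alpha)$ is zero on $\cR'$ and invertible on $\cR''$.
\end{enumerate}
\end{lem}
\begin{proof}
On $\cR'$ we have $\alpha=a\exp(\nu)$ and $\nu^r=0$. So $P(\alpha)=0$ there, and $a\cdot\exp(\nu)$ is the Jordan decomposition of $\alpha$ in the finite-dimensional algebra $\Q_p[\alpha]$. Thus $a$ and $\nu$ lie in this algebra. Multiplication by $\exp(e\lambda/t)$ conjugates $\nu$ into $t\partial$, whose image is $t\cR'$. This proves (1) and the first half of (2).

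Put $\alpha_jf(e)=[a^\flat]^{p^j}f(e+p^jt)$. Frobenius identifies $(\cR'',\alpha_j)$ with $(\cR,\alpha_{j+1})$, so we must show that $P(\alpha_1)$ is invertible on $\cR$. For $j\geq1$ the number $a^{p^j}$ is not conjugate to $a$, because $a$ is neither zero nor a root of unity. Hence $P(\alpha_j)$ is invertible on $\cR'$. It follows that $P(\alpha_j)$ is invertible on $\cR$ as soon as $P(\alpha_{j+1})$ is. As $j\to\infty$, the element $[a^\flat]^{p^j}$ tends $p$-adically in $\Ainf/\mu^r$ to $1$ in the integral case and to $0$ in the analytic case. So $P(\alpha_j)$ tends in operator norm to the non-zero scalar $P(1)$ or $P(0)$, and it is invertible for large $j$.
\end{proof}

\section{Proof of the realization theorem}
Let $V$ be a representation of dimension $d$ which is crystalline in the integral case and semistable in the analytic case. In the analytic case we normalize $B_{\mathrm{st}}=B_\crys[\mathfrak l]$ by $\mathfrak l=\log[a^\flat]$ and $N=-d/d\mathfrak l$, and we embed it in $B_\dR$ by $\mathfrak l\mapsto\lambda$. Let $D=D_{\mathrm{st}}(V)$. In the integral case $N=0$ in all the formulas below.

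After twisting $V$ and choosing $n$ large, we may assume that $D_K$ has a basis $v_1,\dots,v_d$ adapted to the filtration in which $v_i$ has degree $-h_i$, with $1\leq h_i\leq n$. The slopes of $D$ then lie in $[-n,-1]$, and
\[
\mathrm{Fil}^0(D_K\otimes_KB_\dR)=\sum_it^{h_i}B_\dR^+v_i=V\otimes B_\dR^+.
\]

\subsection{A presentation by geometric operators}\label{ss:pres}
For $v\in D\subset V\otimes B_{\mathrm{st}}$ let $v^0=\exp(\mathfrak lN)v\in V\otimes B_\crys$ be its constant term. This extends to a $\varphi$-equivariant isomorphism $x\mapsto x^0$ from $D\otimes_{K_0}B_\crys$ to $V\otimes B_\crys$. It satisfies
\begin{equation}\label{eq:zero}
\sigma(v^0)=\bigl(\exp(\kappa(\sigma)tN)v\bigr)^0,\qquad x^0=\exp(\lambda N)x\ \text{ in }D_K\otimes_KB_\dR.
\end{equation}
We need two standard facts.
\begin{itemize}
\item[(F1)] Let $I^{[r]}=\{x\in A_\crys\mid\varphi^jx\in\mathrm{Fil}^r\text{ for all }j\geq0\}$. This is a closed ideal with $\varphi(I^{[r]})\subset p^rI^{[r]}$, and $\cR_0:=\Ainf[\frac1p]/\mu^r$ maps isomorphically to $B_\crys^+/I^{[r]}[\frac1p]$. See \cite[5.1.3, 5.3.1, 5.3.5]{Fo}.
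\item[(F2)] One has $t^nv^0\in V\otimes B_\crys^+$ for $v\in D$, and there is an exact sequence
\[
0\to V\to(D\otimes_{K_0}B_\crys^+)^{\varphi=1}\xrightarrow{\exp(\lambda N)}(D_K\otimes_KB_\dR^+)/\mathrm{Fil}^0\to0
\]
whose first map is inverse to $x\mapsto x^0$. Indeed, the vector bundle $\mathcal E$ attached to $D$ on the Fargues--Fontaine curve satisfies $t^n\mathcal E\subset V\otimes\cO\subset\mathcal E$, and the sequence is the cohomology sequence of the second inclusion. See \cite{CF} and \cite[Chapter 10]{FF}.
\end{itemize}

\begin{construction}\label{con:Psi}
Choose a basis of $D$ and identify $D\otimes_{K_0}\cH$ with $\cH^d$. On it $\varphi$ denotes the diagonal Frobenius. Let $s_D\colon D\otimes\cH\to D\otimes\cH''$ be the inverse of $\varphi$. It is the composite of a matrix over $K_0=\Q_p[\zeta]$ with $s$. By Lemma \ref{lem:transl}(1) there is a $d\times d$ matrix $\Xi$ over $\Q_p[\alpha]$ whose restriction to $(\cR')^d$ is
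\[
(z_i)\mapsto\exp(-N\nu)\sum_iv_i\otimes\nu^{h_i}z_i\ \in\ D_K\otimes_K\cR'=D\otimes_{K_0}\cR'.
\]
Define $\Psi\colon\cH^d\oplus\cH^d\to\cH^d$ and $\Phi_0\colon\cH^{2d}\to\cH^{2d}$ by
\[
\Psi(x,z)=x-s_Dx-\Xi z,\qquad\Phi_0(x,z)=\bigl(\Psi(x,z),\,P(\alpha)z\bigr).
\]
By Proposition \ref{prop:key}, the entries of $\Psi$ are $\Q_p$-linear combinations of words in $F^*,[a]^*,[\zeta]^*$. The polynomial $P$ has rational coefficients.
\end{construction}

The automorphism $\Theta=\exp(Nt\partial)$ of $D\otimes\cR$ commutes with $\varphi$, since $N\varphi=p\varphi N$ and $\varphi(t)=pt$. Let $\ev\colon D\otimes\cR\to D\otimes\cR_0$ be $\Theta$ followed by $e\mapsto0$; in other words, $\ev$ substitutes $tN$ for $e$. Write $H=\cH(C)$ and $H'=\cH'(C)=\cR'$. These are Banach spaces over $\Q_p$.

\begin{lem}\label{lem:surj}
The map $\Psi\colon H^d\oplus(H')^d\to H^d$ is surjective. For every $v\in V$ its kernel contains an element $(x,z)$ such that $\ev(x)$ and $v$ have the same image in $D\otimes\cR_0$.
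\end{lem}
\begin{proof}
The map $y\mapsto(\varphi y,y')$ identifies $D\otimes H$ with $(D\otimes H)\oplus(D\otimes H')$. It turns $\Psi$ into
\[
(x,z)\mapsto(\varphi x-x,\ x'-\Xi z).
\]
By Lemma \ref{lem:transl}(1), $\Theta$ carries $\Xi((H')^d)$ to $\exp(-\lambda N)\sum_iv_i\otimes t^{h_i}H'$. So after applying $\Theta$ the problem decomposes according to the powers of $e$. Put $H_j=(\W(C)/\mu^j\W(C))[\frac1p]$. We must show, for $j\leq r$, that $\varphi-1$ is surjective on $D\otimes H_j$, and that
\[
\exp(\lambda N)\colon(D\otimes H_j)^{\varphi=1}\to(D_K\otimes B_\dR^+)/(\mathrm{Fil}^0,t^j)
\]
is surjective.

The slopes of $D$ are negative, so $\varphi^{-1}$ is topologically nilpotent on $D\otimes\W(C)$. This gives the first claim. For the second it is enough to treat $j=r$. The kernel and the cokernel of $H_r\to\cR_0$ are rank one isocrystals over $\overline k$, of slopes $r$ and $0$. After tensoring with $D$ neither has slope $0$, so $\varphi-1$ is bijective on both. It is also bijective on $D\otimes I^{[r]}$, where $\varphi$ is topologically nilpotent by (F1) because $r>n$. Hence
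\[
(D\otimes H_r)^{\varphi=1}\simeq(D\otimes\cR_0)^{\varphi=1}\simeq(D\otimes B_\crys^+)^{\varphi=1}.
\]
The second claim now follows from (F2). So does the last assertion of the lemma: we take $\Theta x$ to be the image of $v$ in $D\otimes H_r$, placed in $e$-degree $0$.
\end{proof}

\begin{lem}\label{lem:period}
There is a morphism $\fib(\Phi_0)\to V$ in $\cD$ which sends the element $(x,z)$ of Lemma \ref{lem:surj} to $v$.
\end{lem}
\begin{proof}
By (F1) and (F2) we can define $\Ainf$-linear maps on $D\otimes\cR$ by
\[
\beta(y)=(\mu/t)^n\cdot t^n\ev(y)^0\in V\otimes\cR_0,\qquad\rho(y)=\mu^{-n}\beta(y)\in V\otimes(\mu^{-n}\Ainf/\Ainf).
\]
The map $\rho$ has three properties.

First, it is $G_K$-equivariant. This follows from \eqref{eq:zero}, since $\ev$ turns $\exp(\kappa(\sigma)e)$ into $\exp(\kappa(\sigma)tN)$.

Second, $\rho\,\Xi=0$ on $(\cR')^d$. Indeed, for $y\in D\otimes\cR'$ the element $\rho(y)$ lies in the $\xi$-primary part $V\otimes(t^{-n}B_\dR^+/B_\dR^+)$. By \eqref{eq:zero} it is the class of $\exp(\lambda N)\ev(y)$. For $y=\Xi z$ this belongs to $\sum_it^{h_i}B_\dR^+v_i=V\otimes B_\dR^+$.

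Third, $\varphi\rho=\rho\varphi$ on $D\otimes\cR''$. Indeed, $\varphi\beta(y)=\varphi(\xi)^n\beta(\varphi y)$ for all $y$. An element of $D\otimes\cR''$ has the form $y=\xi^ny_1$, and then
\[
\varphi\rho(y)=\varphi\bigl(\varphi^{-1}(\mu)^{-n}\beta(y_1)\bigr)=\mu^{-n}\varphi(\xi)^n\beta(\varphi y_1)=\rho(\varphi y).
\]

Tensoring with $\W$, we get a map of sheaves $\rho\colon\cH^d\to V\otimes\cQ$ with $\rho s_D=\varphi^{-1}\rho$. Therefore
\[
\rho\bigl(\Psi(x,z)+\Xi z''\bigr)=(1-\varphi^{-1})\rho(x).
\]
By Lemma \ref{lem:transl}(2), the formulas $(x,z)\mapsto\rho(x)$ in degree $0$ and $(y,w)\mapsto\rho(y+\Xi P(\alpha)^{-1}w'')$ in degree $1$ define a map of complexes
\[
[\cH^{2d}\xrightarrow{\Phi_0}\cH^{2d}]\to[V\otimes\cQ\xrightarrow{1-\varphi^{-1}}V\otimes\cQ].
\]
The target is $V$ by \eqref{eq:AS}. For $(x,z)$ as in Lemma \ref{lem:surj}, the element $\mu^n\rho(x)$ has a lift congruent to $\mu^nv$ modulo $\mu^r\Ainf[\frac1p]$. As $\mu\Ainf\subset\W(C)$, we get $\rho(x)=v$.
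\end{proof}

\subsection{From $p$-adic to rational coefficients}\label{ss:coef}
\begin{thm}\label{thm:real}
If $V$ is crystalline, then a Tate twist of $V$ occurs in the Raynaud generic fiber of a smooth quasi-projective $\cO_K$-scheme. If $V$ is de Rham, then a Tate twist of $V$ occurs in a smooth quasi-compact separated rigid space over $K$.
\end{thm}
\begin{proof}
Assume first that $V$ is crystalline, respectively semistable, and keep the notation above. Write $\Psi=\sum_jc_jw_j$ as a finite sum, where $c_j\in\Q_p$ and each $w_j$ is a word in $F^*,[a]^*,[\zeta]^*$ placed in one matrix entry. The surjection of Lemma \ref{lem:surj} has a bounded linear section $\varsigma$, as does any surjection of $\Q_p$-Banach spaces. Choose a power $\delta$ of $p$ such that $|\delta|\cdot\|\varsigma\|\cdot\max_j\|w_j\|<1$, and write
\[
c_j=b_j+\delta c_j',\qquad b_j\in\Q,\quad c_j'\in\Z_p.
\]
Choose distinct primes $\ell_j\equiv1\bmod p$, and put
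\[
\widetilde\Psi=\sum_j(b_j+\delta S_{\ell_j}^*)w_j,\qquad\Phi(x,z)=\bigl(\widetilde\Psi(x,z),\,P([a]^*)z\bigr).
\]
The entries of $\Phi$ are rational combinations of words in $F^*,[a]^*,[\zeta]^*,S_\ell^*$. Let $\mathcal F$ be the fiber of $\Phi$ acting on $(\cH\hot\cA)^{2d}$. By Proposition \ref{prop:key} this arrow is, up to twist and shift, a retract of $\Phi$ acting on $R(Y)^{2d}$. In the analytic case the retraction is defined on some $R(Y_0)$, and the finitely many required identities hold on $R(Y_1)$ for $Y_1$ large enough. So in that case the arrow is a retract of $\Phi\colon R(Y_1)^{2d}\to R(Y_0)^{2d}$. In both cases $\mathcal F$ is realizable by Proposition \ref{prop:cone}.

Define $\vartheta\colon\cA\to\Z_p$ by $\vartheta(U^m)=\prod_j(c_j')^{\mathrm{ord}_{\ell_j}(m)}$. Then $\vartheta(U^1)=1$ and $\vartheta S_{\ell_j}^*=c_j'\vartheta$. So $1\otimes\vartheta$ intertwines $\Phi$ and $\Phi_0$, and Lemma \ref{lem:period} gives a morphism
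\[
\mathcal F\to\fib(\Phi_0)\to V.
\]
It remains to check that $H^0(\mathcal F(C))=\ker\Phi$ surjects onto $V$. We have $\widetilde\Psi=\Psi\otimes1+\mathsf E$, where $\mathsf E=\delta\sum_jw_j\otimes(S_{\ell_j}^*-c_j')$. This operator satisfies $(1\otimes\vartheta)\mathsf E=0$ and $\|\mathsf E\varsigma\|<1$. Given $v\in V$, let $u=(x,z)$ be as in Lemma \ref{lem:surj}, and set
\[
\tilde u=u\otimes U^1-\varsigma(1+\mathsf E\varsigma)^{-1}\mathsf E(u\otimes U^1)\ \in\ \bigl(H^d\oplus(H')^d\bigr)\hot\cA.
\]
Then $\widetilde\Psi\tilde u=0$. Since $P(\alpha)$ kills $H'$, we get $\Phi\tilde u=0$. Moreover $(1\otimes\vartheta)\tilde u=u$, so $\tilde u$ maps to $v$.

Finally, let $V$ be de Rham. By the $p$-adic monodromy theorem \cite{Be}, $V$ becomes semistable over a finite extension $K'$. So a twist of $V|_{G_{K'}}$ occurs in some $X$ over $K'$. If we regard $X$ as a rigid space over $K$, the same twist of the induced representation occurs in it, and the induced representation surjects onto $V$.
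\end{proof}

\section{Fontaine's conjectures without properness}\label{s:conv}
We now prove the converse. The main point is that a morphism $R(X)\to V[-i]$ extends automatically to the cohomology of period sheaves. This is in the spirit of the full faithfulness theorems of Le Bras \cite{LB} and Ansch\"utz--Le Bras \cite{AL}. Here it follows directly from Lemma \ref{lem:torus}.

Let $X$ be a quasi-compact separated rigid space and let $\psi\colon R(X)\to V[-i]$ be a morphism in $\cD$. We represent it by an integral morphism with values in a lattice $V^\circ$. Let $\Lambda$ be one of the $\Z_p[[\mu]]$-algebras $\Z_p[[\mu]]/\mu^r$, for any $r\geq1$, or $\Z_p\langle\mu/p\rangle$. For a complex $M$ of $\Ainf$-modules, write $M_\Lambda$ for the $p$-completed derived tensor product $M\hot_{\Z_p[[\mu]]}\Lambda$. Put $A_\Lambda=(\Ainf)_\Lambda$. Both $A_\Lambda$ and $\W(C)_\Lambda$ are $p$-torsion-free modules, because $\mu$ is a non-zero-divisor modulo $p$.

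\begin{lem}\label{lem:ext}
There is a $G_K$-equivariant $A_\Lambda$-linear map, natural in $\Lambda$,
\[
\psi_\Lambda\colon H^i(R\Gamma(X_C,\W)_\Lambda)\to V^\circ\otimes\W(C)_\Lambda,
\]
such that $\psi_\Lambda(xw)=\psi(x)\otimes w$ for $x\in H^i(X_C,\Z_p)$ and $w\in\W(C)_\Lambda$.
\end{lem}
\begin{proof}
Let $\gamma$ act on $\Lambda$ by $[\eps]^{-1}$. Then each $\Lambda/p^m$ defines an ind-finite local system on the unit circle $S=\widehat{\mathbb G}_{m,K}$. Evaluate $\psi$ on $S$ and tensor with $\Lambda$. This gives a map
\[
H^{i+1}(X_C\times S_C,\Lambda)\to V^\circ\otimes H^1(S_C,\Lambda).
\]
By Lemmas \ref{lem:torus} and \ref{lem:gamma}, the summands given by the orbit of $T$ are the source and the target of $\psi_\Lambda$, both twisted by $(-1)$. We define $\psi_\Lambda$ as the corresponding component. It is equivariant, $\Lambda$-linear and natural in $\Lambda$. The formula for $\psi_\Lambda(xw)$ holds because the map commutes with cup products by classes from $S_C$.

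Since $\psi$ is a morphism of sheaves on the big site, the map also commutes with translation of $S_C$ by any $c\in\cO_{\overline K}^\times$. Here a choice of $c^\flat$ identifies $\Lambda$ with its translate, and the translation then acts on our summands by $[c^\flat]$. Every element of $\cO_C^\flat/\mu^r$ is a sum of two elements of the form $c^\flat$. So $\Lambda$ and the $[c^\flat]$ generate a $p$-adically dense subring of $A_\Lambda$. The target of $\psi_\Lambda$ is $p$-adically separated, and therefore $\psi_\Lambda$ is $A_\Lambda$-linear.
\end{proof}

\begin{thm}\label{thm:conv}
If $V$ occurs in a smooth quasi-compact separated rigid space $X$, then $V$ is de Rham. If moreover $X$ is the generic fiber of a smooth separated formal $\cO_K$-scheme $\mathfrak X$, then $V$ is crystalline.
\end{thm}
\begin{proof}
Let $\psi$ be surjective on $H^i$. Take $\Lambda=\Z_p[[\mu]]/\mu^r$ in Lemma \ref{lem:ext}, invert $p$, and pass to the factor $B_\dR^+/t^r$ of $A_\Lambda[\frac1p]$. On this factor $\W$ and $\mathbb A_{\mathrm{inf}}$ agree, because $\varphi^{-1}(\mu)\in\W(C)$ becomes a unit. We obtain compatible maps $H^i(X_C,\mathbb B_\dR^+/t^r)\to V\otimes B_\dR^+/t^r$. In the limit they give an equivariant $B_\dR^+$-linear map
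\[
H^i(X_C,\mathbb B_\dR^+)\to V\otimes B_\dR^+.
\]
It extends $\psi$, so it is surjective.

By \cite[Theorem 1.8]{Bo1} there is an equivariant equivalence of solid complexes between $R\Gamma(X_C,\mathbb B_\dR^+)$ and $\mathrm{Fil}^0(R\Gamma_\dR(X)\hot_KB_\dR)$. Let $Z^i$ be the Banach space of $i$-cocycles in the \v Cech--de Rham complex of a finite affinoid cover of $X$. We get an equivariant map $Z^i\hot_KB_\dR^+\to H^i(X_C,\mathbb B_\dR^+)$ with cokernel killed by $t^{\dim X}$.

The composite $Z^i\hot_K(B_\dR^+/t^r)\to V\otimes B_\dR^+/t^r$ is continuous. Indeed, a null sequence in the source defines a class in $H^i(X_C\times(\mathbb N\cup\infty),\mathbb A_{\mathrm{inf}}/\xi^r)[\frac1p]$. So one power of $p$ makes all its terms integral, and its image is bounded. Now $Z^i$ spans a dense submodule of the source, and all $B_\dR^+$-submodules of the target are closed. It follows that the image of $Z^i$ spans $V\otimes B_\dR$. This image consists of Galois invariants, so $V$ is de Rham.

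For the second claim take $\Lambda=\Z_p\langle\mu/p\rangle$. Recall the ring $A_{\max}=\Ainf\langle\xi/p\rangle$, which contains $A_\crys$ and satisfies $(V\otimes A_{\max}[\frac1t])^{G_K}=D_\crys(V)$. Since $\xi$ divides $\mu$ and $\varphi(\xi)\equiv\mu^{p-1}\bmod p$, we have equivariant maps
\[
A_\crys\xrightarrow{\ \varphi\ }A_\Lambda\to A_{\max}.
\]
We use two comparison results. First, the complex $A\Omega=L\eta_\mu R\nu_*\mathbb A_{\mathrm{inf}}$ of \cite{BMS} maps to $R\nu_*\mathbb A_{\mathrm{inf}}$, where $\nu$ now denotes the projection from the pro-\'etale site of $X_C$ to $\mathfrak X_{\cO_C}$. In any bounded range of degrees the cone is killed by a power of $\mu$. Second, $R\Gamma(\mathfrak X_{\cO_C},A\Omega)\hot A_\crys$ is the crystalline cohomology of $\mathfrak X_{\cO_C/p}$ \cite[Theorem 12.1]{BMS}, and the latter is equivariantly isogenous to $R\Gamma_\crys(\mathfrak X_k/W(k))\hot A_\crys$ (\cite[Proposition 13.21]{BMS}, \cite[Appendix B]{KP}).

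Extend scalars along $\varphi\colon A_\crys\to A_\Lambda$ and use that Frobenius is an automorphism of $\mathbb A_{\mathrm{inf}}$. We get an equivariant $A_\Lambda$-linear map
\[
M:=H^i\bigl(R\Gamma_\crys(\mathfrak X_k/W(k))\hot_{W(k),\varphi}A_\Lambda\bigr)\to H^i(R\Gamma(X_C,\mathbb A_{\mathrm{inf}})_\Lambda).
\]
It becomes bijective after inverting $\mu$, which also inverts $p$. Compose it with $x\mapsto\mu^{-1}\psi_\Lambda(\mu x)$, which is defined because $\mu\mathbb A_{\mathrm{inf}}\subset\W$. The result is an equivariant $A_\Lambda$-linear map
\[
M\to V^\circ\otimes\mu^{-1}A_{\max}
\]
whose image spans $V\otimes B_\dR$.

The module $A_\Lambda$ is topologically free over $W(k)$. Represent crystalline cohomology by a complex of complete torsion-free modules. Then the cocycles of the completed tensor product are the completed tensor product of the cocycles. So the $A_\Lambda$-span of $H^i_\crys(\mathfrak X_k/W(k))$ is $p$-adically dense in $M$. Reducing modulo powers of $t$ as before, we see that the image of $H^i_\crys(\mathfrak X_k/W(k))$ already spans $V\otimes B_\dR$. This image lies in $D_\crys(V)$. Hence $\dim_{K_0}D_\crys(V)\geq\dim V$, and $V$ is crystalline.
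\end{proof}

Both properties are invariant under Tate twists. So Theorems \ref{thm:A} and \ref{thm:B} follow from Theorems \ref{thm:real} and \ref{thm:conv}.

\end{document}
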